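\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\kk}{{\sf k}}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\bH}{\mathbb H}
\newcommand{\id}{\mathrm{id}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\Hom}{\mathcal{H}om}
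\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cha}{char}

\title{Spaces of commuting nilpotent matrices having a given constant Jordan type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A space of commuting nilpotent matrices has constant Jordan type $P$ if the partition $P$ gives the sizes of the Jordan blocks of each of its nonzero elements. In 2008 J.~Carlson, E.~Friedlander and J.~Pevtsova asked which partitions occur as constant Jordan types of modules, a basic case being that of an elementary abelian $p$-group of rank $r$.\par
We answer this question in every rank for all partitions having fewer than $p$ parts, both for the Jordan type and for the stable Jordan type. The bound on the number of parts is sharp in rank two. In characteristic zero we need no bound: a partition $P\ne(1^n)$ is the constant Jordan type of an $r$-dimensional commuting space if and only if the parts of its conjugate differ pairwise by at least $r-1$. The proof reduces to an almost rectangular subquotient, resembling the U-chains of the nilpotent commutator, and applies a trace identity to it.
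\end{abstract}

\tableofcontents

\section{Introduction.}
Let $\kk$ be an algebraically closed field and let $V$ be a finite-dimensional vector space over $\kk$. A \emph{commuting family of rank $r$} on $V$ is a linear map
\[
a\mapsto B_a=a_1B_1+\cdots+a_rB_r,\qquad a\in\kk^r,
\]
where $B_1,\ldots,B_r$ are pairwise commuting nilpotent endomorphisms of $V$. The family has \emph{constant Jordan type} $P$ if the partition $P$ lists the sizes of the Jordan blocks of $B_a$ for every $a\ne0$. Unless all parts of $P$ equal one, the $B_i$ are then a basis of an $r$-dimensional space of matrices. We write $n_j$ for the number of parts of $P$ equal to $j$, and $P^\vee$ for the conjugate partition.

When $\cha\kk=p$ and each $B_i^p=0$, a commuting family is a module for the elementary abelian group $E=(\mathbb Z/p)^r$. J.~Carlson, E.~Friedlander and J.~Pevtsova introduced modules of constant Jordan type in \cite{CFP}. They asked which partitions are the Jordan types of such modules \cite[Question 9.1]{CFP}, and likewise for the \emph{stable} Jordan types, in which the parts equal to $p$ are discarded. D.~Benson determined the stable types having one part \cite{Ben1}, and later those whose parts add up to at most $\min\{r-1,p-2\}$ \cite{Ben2}. S.~Baland found restrictions on stable types having two parts \cite{Bal}. Further restrictions were obtained in \cite{Ben3} from the Chern classes of the vector bundles of \cite{BP,FP}; the book \cite{BenBook} gives an account of the subject. These results do not decide, for a general partition, whether it occurs.

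In characteristic zero the case of largest part two is classical. It amounts to the theorem of R.~Westwick that a space of $m\times m'$ matrices of constant rank $c>0$ has dimension at most $m+m'-2c+1$ \cite{Wes}. There is also a large literature on the Jordan types of two commuting nilpotent matrices: see \cite{IKVZ,IKM,Obl} and the survey \cite{Kos}. Our first step resembles the way in which A.~Iarrobino, L.~Khatami, B.~Van Steirteghem and R.~Zhao \cite{IKVZ}, following P.~Oblak, use U-chains to reduce a question about $P$ to its almost rectangular pieces.
\vskip 0.2cm

We prove the following classification.

\begin{theorem}\label{mainthm}
Let $r\ge2$ and let $P$ be a partition with largest part $d$. Assume that $\cha\kk$ is zero or is greater than the number of parts of $P$. The following are equivalent.
\begin{enumerate}[i.]
\item There is a commuting family of rank $r$ having constant Jordan type $P$.
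\item $n_j\ge r-1$ for every $j$ with $1\le j<d$.
\item The parts of $P^\vee$ differ pairwise by at least $r-1$.
\end{enumerate}
If $\cha\kk=p\ge d$, these are also equivalent to $P$ being the Jordan type of a $\kk E$-module of constant Jordan type, where $E=(\mathbb Z/p)^r$.
\end{theorem}

\begin{remark}
We refer to this as the {\sc Multiplicity Theorem}. For $d\ge 2$ it says that the largest commuting space whose nonzero elements all have Jordan type $P$ has dimension
\begin{equation}\label{dimeq}
1+\min\{n_1,\ldots,n_{d-1}\}.
\end{equation}
For $r=3$ condition (iii) says that $P^\vee$ is a Rogers--Ramanujan partition.
\end{remark}

A stable type carries no information about the number of parts equal to $p$, so Theorem~\ref{mainthm} does not apply to it. The answer here is stated using the following notion.

\begin{definition}[Scarce]\label{scarcedef}
Fix a prime $p$, an integer $r\ge2$ and a partition $P$ whose parts are at most $p-1$. An integer $j$ with $1\le j\le p-1$ is \emph{scarce} if $n_j\le r-2$.
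\end{definition}

\begin{theorem}[Stable Theorem]\label{stablethm}
Let $\cha\kk=p$, let $E=(\mathbb Z/p)^r$ with $r\ge2$, and let $P$ be a partition whose parts are at most $p-1$.
\begin{enumerate}[i.]
\item If no part of $P$ lies strictly between two scarce integers, then $P$ is the stable type of a $\kk E$-module of constant Jordan type.
\item If $P$ is such a stable type, and some part of $P$ lies strictly between the scarce integers $s<t$, then $n_s+n_{s+1}+\cdots+n_t\ge p$.
\end{enumerate}
In particular, a partition having fewer than $p$ parts is such a stable type if and only if none of its parts lies strictly between two scarce integers.
\end{theorem}

Neither theorem extends to partitions having $p$ parts (Example \ref{sharpex}). For partitions having $p$ or more parts our results give necessary conditions and sufficient conditions, but not a full answer.

\begin{table}[ht]
\[
\begin{array}{|l|l|c|}
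\hline
P&P^\vee&\text{largest dimension}\\
\hline
(2,1^8)&(9,1)&9\\
(2^2,1^6)&(8,2)&7\\
(2^3,1^4)&(7,3)&5\\
(2^4,1^2)&(6,4)&3\\
(3,2^2,1^3)&(6,3,1)&3\\
(3,2,1^5)&(7,2,1)&2\\
(3,2^3,1)&(5,4,1)&2\\
(3^2,2,1^2)&(5,3,2)&2\\
(4,3,2,1)&(4,3,2,1)&2\\
\hline
\end{array}
\]
\caption{Commuting spaces of $10\times10$ matrices of constant Jordan type $P$.}\label{tentable}
\end{table}

\begin{example}
Let $\cha\kk=0$. Table \ref{tentable} lists the partitions of $10$ that occur for a commuting space of dimension at least two. For the $32$ other partitions $P\ne(1^{10})$ the largest dimension is one.

Now let $\cha\kk=p\ge5$. In rank two the stable types having two parts are
\[
(1,1),\quad(p-1,1),\quad(p-1,p-1),\quad(2,1),\quad(p-1,p-2),
\]
and in rank $r\ge3$ only the first three occur.
\end{example}

\subsubsection{Overview.}
Section \ref{subquotsec} recalls U-chains and introduces the almost rectangular subquotient on which the proof takes place. Section \ref{cohsec} collects the facts about cohomology and traces that we use. In Section \ref{constructsec} we construct a family for each partition listed in Theorem \ref{mainthm}. The central step is the factorization of a cohomology class in Section \ref{factorsec}. From it we derive in Section \ref{completesec} the Congruence Theorem~\ref{congthm}, valid in all characteristics, which shows that the list is complete. Section \ref{modularsec} contains the proof of Theorem \ref{stablethm} and discusses partitions having at least $p$ parts.

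\section{Preliminaries.}
\subsection{Notation and the almost rectangular subquotient.}\label{subquotsec}
For a partition $P$ and $j\ge0$ put
\[
N_j=\sum_{i>j}n_i.
\]
The parts of $P^\vee$ are $N_0\ge N_1\ge\cdots\ge N_{d-1}$, and $N_{j-1}-N_j=n_j$. So conditions (ii) and (iii) of Theorem \ref{mainthm} are the same. If $B$ is nilpotent of Jordan type $P$, then
\begin{equation}\label{rankeq}
N_j=\rank B^j-\rank B^{j+1}.
\end{equation}

A partition is \emph{almost rectangular} if its parts differ pairwise by at most one. The nilpotent commutator of $B$ is studied in \cite{IKVZ,Obl} through a poset which has a row of $i$ vertices for each part $i$ of $P$. The \emph{U-chain} $C_b$ of this poset consists of the rows of the almost rectangular subpartition $(b^{n_b},(b-1)^{n_{b-1}})$, together with two vertices from each longer row. Its length is
\begin{equation}\label{Ueq}
b\,n_b+(b-1)n_{b-1}+2N_b.
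\end{equation}
The chain gets from one vertex of a row of length $b$ to the next by a detour through the rows of length $b-1$, along the elementary maps called $\beta$ and $\alpha$ in \cite[\S2.2]{IKVZ}.

We will use no theorem about this poset, but both features have analogues in our proof. The first, that all longer rows count alike and contribute two vertices each, is realized by a subquotient of $V$.

\begin{lemma}\label{subquotlem}
Let $B$ be nilpotent of Jordan type $P$ and let $j\ge1$. Every endomorphism commuting with $B$ acts on
\[
G_j(B)=\ker B^{j+1}/\ker B^{j-1},
\]
and $B$ acts on it with the almost rectangular Jordan type $(2^{N_j},1^{n_j})$.
\end{lemma}
\begin{proof}
Both kernels are invariant under the centralizer of $B$. A Jordan block of size $i$ contributes to $G_j(B)$ a cyclic module of length $\min\{i,j+1\}-\min\{i,j-1\}$. This length is $0$, $1$ or $2$ according as $i<j$, $i=j$ or $i>j$.
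\end{proof}

The dimension $n_j+2N_j$ of $G_j(B)$ is the value of \eqref{Ueq} at $b=2$ for the partition obtained from $P$ by deleting its first $j-1$ columns. The second feature, the detour through the shorter rows, will appear in Proposition \ref{factorprop}.

\subsection{Background: bundles with commuting operators.}\label{cohsec}
Fix $r\ge2$. Let $X=\mathbb A^r\setminus\{0\}$, with coordinates $a_1,\ldots,a_r$ and structure sheaf $\OO$. It is covered by the affine open sets $U_i=\{a_i\ne0\}$. Tensor products are taken over $\OO$.

Let $\widetilde\Lambda$ be the exterior algebra on a free $\OO$-module with basis $e_1,\ldots,e_r$. Let $\iota$ be the $\OO$-linear odd derivation of $\widetilde\Lambda$ with $\iota(e_i)=a_i$. The map $\iota:\widetilde\Lambda^1\to\OO$ is surjective, so its kernel $\KK$ is a subbundle of rank $r-1$. We denote by $\Lambda\subset\widetilde\Lambda$ the exterior algebra on $\KK$, and regard it as a complex with zero differential.

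\begin{definition}[Bundle with operators]
A \emph{bundle with operators} is a vector bundle $\EE$ on $X$ together with commuting $\OO$-linear endomorphisms $x_1,\ldots,x_r$. We put
\[
\theta=\sum_i a_ix_i,\qquad \varphi_\EE=\sum_i x_i\otimes e_i\in\Gamma(X,\End(\EE)\otimes\widetilde\Lambda^1).
\]
We say that $\EE$ is \emph{null} if $\theta=0$.
\end{definition}

We multiply homomorphisms with coefficients in $\widetilde\Lambda$ by the rule $(s\otimes\lambda)(s'\otimes\lambda')=ss'\otimes\lambda\wedge\lambda'$. Since the $x_i$ commute, $\varphi_\EE\varphi_\EE=0$. Also $\iota(\varphi_\EE)=\theta$, so $\varphi_\EE$ has coefficients in $\KK$ when $\EE$ is null.

For two bundles with operators, $\widetilde C(\EE,\EE')=\Hom(\EE,\EE')\otimes\widetilde\Lambda$ is a complex with differential
\[
\partial s=\varphi_{\EE'}s-(-1)^\nu s\varphi_\EE\qquad(s\text{ of degree }\nu).
\]
If both bundles are null, then $C(\EE,\EE')=\Hom(\EE,\EE')\otimes\Lambda$ is a subcomplex. This is the complex familiar from the theory of Higgs bundles \cite{Sim}. Composition is a map of complexes. So are the unit $\Lambda\to C(\EE,\EE)$, $\lambda\mapsto\id\otimes\lambda$, and the trace $\tr:C(\EE,\EE)\to\Lambda$; for the trace this follows from
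\begin{equation}\label{cycliceq}
\tr(ss')=(-1)^{\nu\nu'}\tr(s's)\qquad(s,s'\text{ of degrees }\nu,\nu').
\end{equation}
For null bundles we denote the hypercohomology groups by
\[
\bH^*(\EE,\EE')=\bH^*(X,C(\EE,\EE')),\qquad R=\bH^*(X,\Lambda)=\bigoplus_{q,\nu}H^q(X,\Lambda^\nu).
\]

We use the standard properties of the cup product for bounded complexes of vector bundles \cite[Cohomology of Sheaves]{Stacks}. It is associative and natural for maps of complexes. The signed interchange of two tensor factors carries $\psi\cup\psi'$ to $(-1)^{\deg\psi\deg\psi'}\psi'\cup\psi$. Finally, it can be computed on \v Cech cochains for the cover $\{U_i\}$, as follows. Let $s$ and $s'$ be cochains of \v Cech degrees $q,q'$ and exterior degrees $\nu,\nu'$, and let $\delta$ be the \v Cech differential. Then the total differential and the product are
\begin{equation}\label{cecheq}
Ds=\delta s+(-1)^q\partial s,\qquad
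(s\cdot s')_{i_0\ldots i_{q+q'}}=(-1)^{\nu q'}s_{i_0\ldots i_q}\,s'_{i_q\ldots i_{q+q'}}.
\end{equation}

On $U_i$ put $\epsilon_i=e_i/a_i$, so that $\iota(\epsilon_i)=1$. The cocycle $(\delta\epsilon)_{il}=\epsilon_l-\epsilon_i$ takes values in $\KK$. It defines a class
\[
\kappa\in H^1(X,\KK)\subset R
\]
of total degree two.

\begin{lemma}\label{kappalem}
We have $\kappa^m\ne0$ in $R$ for $1\le m\le r-1$.
\end{lemma}
\begin{proof}
It suffices to treat $m=r-1$. Up to sign, $\kappa^{r-1}$ is represented by the section
\[
(\epsilon_2-\epsilon_1)\wedge\cdots\wedge(\epsilon_r-\epsilon_{r-1})
=\iota(\epsilon_1\wedge\cdots\wedge\epsilon_r)
=\frac{\iota(e_1\wedge\cdots\wedge e_r)}{a_1\cdots a_r}
\]
over $U_1\cap\cdots\cap U_r$. The numerator vanishes nowhere on $X$, so it trivializes the line bundle $\Lambda^{r-1}$. The class of $1/(a_1\cdots a_r)$ in $H^{r-1}(X,\OO)$ is nonzero, because every monomial of a coboundary has a nonnegative exponent in some variable.
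\end{proof}

Part (b) of the next lemma is the fundamental trace identity for matrices (see \cite{Pro}), transferred to hypercohomology. Fixed points of a permutation count as cycles.

\begin{lemma}[Trace identities]\label{tracelem}
Let $\FF$ and $\HH$ be null bundles with operators.
\begin{enumerate}[(a)]
\item If $f\in\bH^1(\FF,\HH)$ and $g\in\bH^1(\HH,\FF)$, then $\tr((fg)^m)=-\tr((gf)^m)$ for all $m\ge1$.
\item If $m>\rank\HH$ and $\psi\in\bH^2(\HH,\HH)$, then in $R$ we have
\[
\sum_{\sigma\in\mathfrak S_m}\sgn(\sigma)\prod_{c\text{ a cycle of }\sigma}\tr\bigl(\psi^{|c|}\bigr)=0.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{cycliceq} and the interchange rule for cup products, the formula \eqref{cycliceq} holds also for hypercohomology classes, with $\nu,\nu'$ their total degrees. Applying it to the classes $f$ and $(gf)^{m-1}g$, both of odd degree, gives (a).

For (b), define $\tau_\sigma:C(\HH,\HH)^{\otimes m}\to\Lambda$ by
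\[
\tau_\sigma\bigl((s_1\otimes\lambda_1)\otimes\cdots\otimes(s_m\otimes\lambda_m)\bigr)
=\Bigl(\prod_{(i_1\ldots i_l)}\tr(s_{i_1}\cdots s_{i_l})\Bigr)\lambda_1\wedge\cdots\wedge\lambda_m,
\]
where the product runs over the cycles of $\sigma$. One obtains $\tau_\sigma$ by a signed reordering of the tensor factors that lists the cycles consecutively, followed by composition within each cycle, traces, and multiplication in $\Lambda$. Hence it is a map of complexes. Since $\psi$ has even degree, the $m$-fold cup product $\psi\cup\cdots\cup\psi$ is unchanged by the reordering. So $\tau_\sigma$ sends it to $\prod_c\tr(\psi^{|c|})$.

It remains to see that $\sum_\sigma\sgn(\sigma)\tau_\sigma$ is the zero map. The product of traces in the definition of $\tau_\sigma$ is the trace on $\HH^{\otimes m}$ of $s_1\otimes\cdots\otimes s_m$ composed with the permutation of factors associated to $\sigma$. The signed sum of these permutations acts as zero on $\HH^{\otimes m}$: as $m>\rank\HH$, each tensor product of $m$ vectors from a local basis of $\HH$ has a repeated factor.
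\end{proof}

\section{The constant Jordan types of commuting families.}
We first construct the families whose existence is asserted in Theorem \ref{mainthm} (Proposition~\ref{constructprop}). We then show that no other Jordan types occur (Theorem \ref{congthm}).

\subsection{Constructing the families.}\label{constructsec}
We iterate the usual construction of spaces of constant rank by multiplication of polynomials (see \cite{Wes}). For $r=2$ the resulting modules are close to the duals of the $W$-modules of \cite{CFS}.

\begin{proposition}[Multiplicity Theorem, part I]\label{constructprop}
Let $P$ be a partition with largest part $d$, such that $n_j\ge r-1$ for $1\le j<d$. In any characteristic there is a commuting family of rank $r$ and constant Jordan type $P$ in which every product of $d$ members is zero.
\end{proposition}
\begin{proof}
For $1\le i\le d$ let $V_i$ be the space of polynomials in $\kk[z]$ of degree less than $N_{i-1}$, and put $V=V_1\oplus\cdots\oplus V_d$. Let $B_a$ be zero on $V_1$. For $i\ge2$ let it map $V_i$ to $V_{i-1}$ by multiplication by
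\[
a_1+a_2z+\cdots+a_rz^{r-1}.
\]
This is well defined since $N_{i-2}-N_{i-1}=n_{i-1}\ge r-1$. The maps $B_a$ commute, and a product of $d$ of them is zero. For $a\ne0$ each map $V_i\to V_{i-1}$ is injective, so $\ker B_a^i=V_1\oplus\cdots\oplus V_i$. Thus $B_a$ has $\dim V_i=N_{i-1}$ blocks of size at least $i$, and its Jordan type is $P$.
\end{proof}

\begin{example}
For $P=(3,2^2,1^3)$ and $r=3$, the spaces $V_3,V_2,V_1$ consist of the polynomials of degree at most $0$, $2$ and $5$, and the family acts through quadratic polynomials.
\end{example}

\subsection{Factorization through the short blocks.}\label{factorsec}
Let $\GG$ be a bundle with operators such that $\theta^2=0$, and such that $\theta$ has the same Jordan type $(2^N,1^u)$ on every fibre. Since $X$ is reduced, $\im\theta\subset\ker\theta$ are subbundles of $\GG$. They are invariant under the $x_i$. The quotients
\[
\FF=\GG/\ker\theta,\qquad\HH=\ker\theta/\im\theta
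\]
are null bundles with operators, of ranks $N$ and $u$. Moreover $\theta$ induces an isomorphism $\FF\to\im\theta$ commuting with the $x_i$.

\begin{proposition}\label{factorprop}
There are classes $f\in\bH^1(\FF,\HH)$ and $g\in\bH^1(\HH,\FF)$ such that
\[
gf=-\id_\FF\otimes\kappa\quad\text{in }\bH^2(\FF,\FF).
\]
\end{proposition}
\begin{proof}
\noindent{\bf Step 1.} \emph{Local splittings.} Let $\LL=\FF\oplus\HH\oplus\FF$, with the diagonal operators. The flag $\im\theta\subset\ker\theta\subset\GG$ splits as a flag of vector bundles over each affine set $U_i$. So we may choose $\OO$-linear isomorphisms $\rho_i:\LL|_{U_i}\to\GG|_{U_i}$ whose three components are a section of $\GG\to\FF$, a section of $\ker\theta\to\HH$, and the isomorphism $\FF\to\im\theta$. Put $\varphi_i=\rho_i^{-1}\varphi_\GG\rho_i$. Then $\varphi_i=\varphi_\LL+A_i$ and $\rho_i^{-1}\rho_l=1+w_{il}$, where
\[
A_i=\begin{pmatrix}0&0&0\\ \beta_i&0&0\\ \gamma_i&\alpha_i&0\end{pmatrix},\qquad
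w_{il}=\begin{pmatrix}0&0&0\\ \xi_{il}&0&0\\ \zeta_{il}&\eta_{il}&0\end{pmatrix}.
\]
The entries of $A_i$ have exterior degree one, and those of $w_{il}$ have exterior degree zero. The matrix $\iota(\varphi_i)=\rho_i^{-1}\theta\rho_i$ has $\id_\FF$ in its lower left corner and zeros elsewhere. Therefore
\begin{equation}\label{iotaeq}
\iota(\alpha_i)=0,\qquad\iota(\beta_i)=0,\qquad\iota(\gamma_i)=\id_\FF.
\end{equation}

\noindent{\bf Step 2.} \emph{A quadratic equation.} Regard $\mu=A+w$ as a \v Cech cochain of total degree one with values in $\widetilde C(\LL,\LL)$. We claim that
\begin{equation}\label{MCeq}
D\mu+\mu\cdot\mu=0.
\end{equation}
By \eqref{cecheq}, the components of the left side in \v Cech degrees $0$, $1$ and $2$ are
\begin{align*}
\varphi_\LL A_i+A_i\varphi_\LL+A_iA_i&=\varphi_i\varphi_i,\\
(A_l-A_i)-(\varphi_\LL w_{il}-w_{il}\varphi_\LL)-A_iw_{il}+w_{il}A_l&=(1+w_{il})\varphi_l-\varphi_i(1+w_{il}),\\
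(w_{lm}-w_{im}+w_{il})+w_{il}w_{lm}&=(1+w_{il})(1+w_{lm})-(1+w_{im}).
\end{align*}
The first vanishes because $\varphi_\GG\varphi_\GG=0$. The other two vanish by the definitions of $\varphi_i$ and $w_{il}$. This proves the claim.

\noindent{\bf Step 3.} \emph{The corner entry.} The entries of $\mu$ are the cochains
\[
f=\beta+\xi,\qquad g=\alpha+\eta,\qquad h=\gamma+\zeta.
\]
As $\varphi_\LL$ is diagonal, $D$ acts entry by entry, and \eqref{MCeq} says that
\[
Df=0,\qquad Dg=0,\qquad Dh+g\cdot f=0.
\]
By \eqref{iotaeq}, the cocycles $f$ and $g$ take values in the subcomplexes $C(\FF,\HH)$ and $C(\HH,\FF)$. Again by \eqref{iotaeq}, the cochain $h'=h-\id_\FF\otimes\epsilon$ takes values in $C(\FF,\FF)$. We have $\partial(\id_\FF\otimes\epsilon_i)=0$, so $D(\id_\FF\otimes\epsilon)=\id_\FF\otimes\delta\epsilon$. Hence
\[
g\cdot f=-\id_\FF\otimes\delta\epsilon-Dh'.
\]
This is an identity in the \v Cech complex of $C(\FF,\FF)$, and the Proposition follows.
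\end{proof}

\begin{remark}
The class $\id_\FF\otimes\kappa$ may be viewed as the obstruction to thickening $\FF$ to a bundle on which $\theta$ has only blocks of size two. Taking the trace of an obstruction class is a standard device in deformation theory (see \cite{BF}). In our situation the obstruction need not vanish. It factors through a bundle of rank $u$ by classes of odd degree, and we will use the traces of all its powers up to the $(u+1)$-st.
\end{remark}

\subsection{Completeness of the list.}\label{completesec}
\begin{theorem}[Congruence Theorem]\label{congthm}
Let $a\mapsto B_a$ be a commuting family of rank $r$, in any characteristic, and let $j\ge1$. Assume that the ranks of $B_a^{j-1}$, $B_a^j$ and $B_a^{j+1}$ are independent of $a\ne0$, so that by \eqref{rankeq} the integers $N_j$ and $n_j$ of $B_a$ are as well. If $n_j\le r-2$, then
\begin{equation}\label{congeq}
N_j(N_j+1)\cdots(N_j+n_j)=0\quad\text{in }\kk.
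\end{equation}
\end{theorem}
\begin{proof}
Put $N=N_j$ and $u=n_j$. We make $V\otimes_\kk\OO$ a bundle with operators by setting $x_i=B_i$. Then $\theta$ acts on the fibre at $a$ as $B_a$; this is the operator used in \cite{BP,FP}. By hypothesis $\ker\theta^{j-1}$ and $\ker\theta^{j+1}$ are subbundles, with fibres $\ker B_a^{j-1}$ and $\ker B_a^{j+1}$. So
\[
\GG=\ker\theta^{j+1}/\ker\theta^{j-1}
\]
is a bundle with operators whose fibre at $a$ is $G_j(B_a)$. By Lemma \ref{subquotlem}, $\theta$ has Jordan type $(2^N,1^u)$ on every fibre of $\GG$.

Take $\FF,\HH,f,g$ as in Proposition \ref{factorprop}, and put $\psi=fg\in\bH^2(\HH,\HH)$. For $l\ge1$ we have $(gf)^l=\id_\FF\otimes(-\kappa)^l$. Since $\FF$ has rank $N$, Lemma \ref{tracelem}(a) gives
\[
\tr(\psi^l)=-N(-\kappa)^l.
\]
Now apply Lemma \ref{tracelem}(b) with $m=u+1$. Write $\mathrm{cyc}(\sigma)$ for the number of cycles of $\sigma$, and recall that $\sum_{\sigma\in\mathfrak S_m}\sgn(\sigma)z^{\mathrm{cyc}(\sigma)}=z(z-1)\cdots(z-m+1)$. We obtain
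\[
0=(-\kappa)^{u+1}\sum_{\sigma\in\mathfrak S_{u+1}}\sgn(\sigma)(-N)^{\mathrm{cyc}(\sigma)}
=N(N+1)\cdots(N+u)\,\kappa^{u+1}.
\]
As $u+1\le r-1$, the class $\kappa^{u+1}$ is a nonzero element of the $\kk$-vector space $R$, by Lemma \ref{kappalem}. This proves \eqref{congeq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
We saw in Section \ref{subquotsec} that (ii) and (iii) are equivalent. By Proposition \ref{constructprop}, (ii) implies (i). When $\cha\kk=p\ge d$, the family constructed there satisfies $B_i^p=0$, so it is a $\kk E$-module.

Assume (i), and suppose that $n_j\le r-2$ for some $j$ with $1\le j<d$. Then $N_j\ge1$, and $N_j+n_j$ is at most the number of parts of $P$. By the hypothesis on $\cha\kk$, no factor in \eqref{congeq} is zero in $\kk$. This contradicts Theorem \ref{congthm}.
\end{proof}

\begin{remark}
Formula \eqref{dimeq} fails for spaces that do not commute. For example,
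\[
\begin{pmatrix}0&a_1&0\\ a_2&0&a_1\\ 0&-a_2&0\end{pmatrix}
\]
has Jordan type $(3)$ for all $a\ne0$. On the other hand, a space of $m\times m'$ matrices of constant rank $c$ gives a commuting space on $\kk^{m'}\oplus\kk^m$ of constant Jordan type $(2^c,1^{m+m'-2c})$. For this partition \eqref{dimeq} is Westwick's bound.
\end{remark}

The Congruence Theorem also applies to families whose Jordan type is not constant. It bounds the codimension of the locus where the type degenerates, a locus studied for modules in \cite{FPS}.

\begin{corollary}\label{locuscor}
Let $P$ be the Jordan type of the generic member of a commuting family of rank $r$, and assume that $\cha\kk$ is zero or is greater than the number of parts of $P$. Let $j\ge1$ be smaller than the largest part of $P$, with $n_j\le r-2$. Let $Z\subset\mathbb P^{r-1}$ be the closed set where at least one of $B_a^{j-1},B_a^j,B_a^{j+1}$ has less than its generic rank. Then $Z$ is nonempty and has codimension at most $n_j+1$.
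\end{corollary}
\begin{proof}
Otherwise a general linear subspace of $\mathbb P^{r-1}$ of dimension $n_j+1$ misses $Z$. Theorem~\ref{congthm} applies to the corresponding subfamily of rank $n_j+2$, and gives a contradiction as in the proof of Theorem \ref{mainthm}.
\end{proof}

\section{Stable types for elementary abelian $p$-groups.}\label{modularsec}
In this section $\cha\kk=p$ and $E=(\mathbb Z/p)^r$ with $r\ge2$. We prove Theorem \ref{stablethm} in Section \ref{stablesec}, and indicate its limits in Section \ref{limitsec}.

\subsection{Proof of the Stable Theorem.}\label{stablesec}
If $g_1,\ldots,g_r$ generate $E$, then $\kk E=\kk[x_1,\ldots,x_r]/(x_1^p,\ldots,x_r^p)$ with $x_i=g_i-1$. A $\kk E$-module $M$ has constant Jordan type if the commuting family given by the $x_i$ does. This agrees with the original definition by $\pi$-points, see \cite{CFP,BenBook}.

Let $\Omega M$ be the kernel of a projective cover of $M$. For $a\ne0$ the algebra $\kk E$ is free over the subalgebra $\kk[z]/(z^p)$ generated by $\sum a_ix_i$. It follows that if $M$ has constant Jordan type then so has $\Omega M$, and that the stable type of $\Omega M$ is obtained from that of $M$ by replacing each part $i$ by $p-i$.

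\begin{proof}[Proof of Theorem \ref{stablethm}]
\noindent{\bf Part (i).} Let $s$ and $t$ be the smallest and the largest scarce integers; if there are none, put $s=t=1$. Then
\[
n_j\ge r-1\ \text{ for }1\le j<s\text{ and for }t<j\le p-1,\qquad n_j=0\ \text{ for }s<j<t.
\]
Let $P'$ consist of the parts of $P$ that are at most $s$. Let $P''$ have a part $p-i$ for each part $i>s$ of $P$. The parts of $P''$ are at most $p-t$, and each positive integer less than $p-t$ occurs in $P''$ at least $r-1$ times. So each of $P'$ and $P''$ is empty or satisfies the hypothesis of Proposition \ref{constructprop}, with largest part less than $p$. We obtain $\kk E$-modules $M'$ and $M''$, possibly zero, of constant Jordan types $P'$ and $P''$. The module $M'\oplus\Omega M''$ has constant Jordan type, and its stable type is $P$.

\noindent{\bf Part (ii).} Let $M$ have constant Jordan type with stable type $P$. We form the integers $N_j$ from the full Jordan type of $M$, including the parts equal to $p$. Since $s$ and $t$ are scarce, Theorem \ref{congthm} gives multiples $m$ and $m'$ of $p$ with
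\[
N_s\le m\le N_{s-1},\qquad N_t\le m'\le N_{t-1}.
\]
By hypothesis $N_s-N_{t-1}=n_{s+1}+\cdots+n_{t-1}$ is positive. So $m>m'$, and
\[
p\le m-m'\le N_{s-1}-N_t=n_s+\cdots+n_t.
\]
The last assertion of the Theorem follows from (i) and (ii).
\end{proof}

\begin{remark}[Comparison with earlier restrictions]
Suppose that a stable type has a part $i$ with $2\le i\le p-2$. If $i$ is the only part, or if the parts add up to at most $\min\{r-1,p-2\}$, then both $1$ and $p-1$ are scarce, and there are fewer than $p$ parts. Theorem \ref{stablethm} excludes this, and so contains the theorems of \cite{Ben1,Ben2}. Those theorems concern one part, or parts of small sum. Theorem \ref{stablethm} allows up to $p-1$ parts of any sizes, and its condition is also sufficient.

For $\kk E$-modules with $n_j=0$, equation \eqref{congeq} is the congruence conjectured by J.~Rickard, which Benson proved for $j=1$ in \cite{Ben3}. For $r\ge3$ that case does not suffice for our classification, which uses the whole range $0\le n_j\le r-2$.
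\end{remark}

\subsection{Partitions having at least $p$ parts.}\label{limitsec}
\begin{example}\label{sharpex}
Let $r=2$ and $p\ge5$, and let $I$ be the augmentation ideal of $\kk E$. It is noted in \cite{CFP} that $I^{p-2}/I^{p+1}$ has constant Jordan type $(3^{p-2},2^2)$. This partition has exactly $p$ parts. It has $n_1=0$, so it violates condition (ii) of Theorem \ref{mainthm}. Its parts lie strictly between the scarce integers $1$ and $4$, so equality holds in Theorem \ref{stablethm}(ii). Thus in rank two neither the hypothesis on the characteristic in Theorem \ref{mainthm} nor the bound $p$ in Theorem \ref{stablethm} can be improved.
\end{example}

We do not know whether the bound is sharp in higher rank.

\begin{question}
Let $r\ge3$. Consider the stable types of $\kk E$-modules of constant Jordan type that have a part strictly between two scarce integers. What is the least number of parts of such a stable type?
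\end{question}

\end{document}
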